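\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\db}{\overline\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Ca}{\operatorname{Cap}}
\newcommand{\ca}{\operatorname{cap}_K}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Sup-norm estimates with sharp loss]{Sup-norm and H\"older Estimates for $\db$ with Sharp Loss on Domains of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every smooth, bounded pseudoconvex domain of finite type in $\C^n$, $n\ge3$, the $\db$-equation for $(0,1)$-forms can be solved in H\"older spaces with a loss of fewer than $(n-2)/2$ derivatives. No smaller number works for all such domains, even for those defined by polynomials. In $\C^3$, closed forms of class $C^{1/2}$ therefore always have H\"older continuous solutions, and for any smaller exponent there may be no bounded solution. The main tool is a version of H\"ormander's theorem for a norm defined by Monge--Amp\`ere capacity.
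\end{abstract}

\maketitle

\section{Introduction}

A basic question about the Cauchy--Riemann equations is how regular a closed $(0,1)$-form $f$ must be for $\db u=f$ to have a bounded solution. In this paper we answer it for the class of smooth, bounded pseudoconvex domains of finite D'Angelo type in $\C^n$, $n\ge3$.

Around 1970, Grauert and Lieb \cite{GL} and Henkin \cite{He} showed that on strictly pseudoconvex domains it is enough for $f$ to be bounded. Sibony \cite{Si1} in $\C^3$ and Berndtsson \cite{Be} in $\C^2$ found smooth pseudoconvex domains, of infinite type, where this fails. For finite type domains in $\C^2$, sup-norm and H\"older estimates are due to Fefferman and Kohn \cite{FK}, after work of Forn{\ae}ss \cite{Fo}; Range \cite{Ra} obtained them with integral kernels. In higher dimensions they are known under extra hypotheses, such as a diagonalizable Levi form \cite{FKM}, convexity \cite{DFF,Cu}, or lineal convexity \cite{DFi}.

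In 2019, Grundmeier, Simon and Stens{\o}nes \cite{GSS} stated sup-norm and H\"older estimates, with bounded data, for all bounded pseudoconvex domains with real-analytic boundary in $\C^3$, and a conditional version in $\C^n$. In November 2026, Du \cite{Du} disproved the statement in $\C^3$. For each $n\ge3$ he gave a real-analytic domain of type $16$ and a closed form, continuous on its closure, with no bounded solution. Some smoothness of $f$ is therefore needed, and the problem is to find how much. The only H\"older estimates we know of for general finite type domains come from $L^2$ Sobolev theory, where the embedding theorem costs $n$ derivatives.

We find the exact amount, in every dimension $n\ge 3$ and without assuming real-analyticity or a bumping condition. For $s>0$, let $\Lambda^s(\Omega)$ be the H\"older--Zygmund space. It equals $C^s(\overline\Omega)$ when $s$ is not an integer and contains $C^s(\overline\Omega)$ otherwise.

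\begin{mainthm}\label{main1}
Let $\Omega\subset\C^n$, $n\ge3$, be a bounded pseudoconvex domain with $C^\infty$ boundary of finite D'Angelo type. There is $\eta=\eta(\Omega)>0$ with the following property. If $s>\frac{n-2}2-\eta$ and $f$ is a $\db$-closed $(0,1)$-form with coefficients in $\Lambda^s(\Omega)$, then $\db u=f$ has a solution on $\Omega$ with
\[
\norm{u}_{\Lambda^{s-\frac{n-2}{2}+\eta}(\Omega)}\le C_{\Omega,s}\norm{f}_{\Lambda^s(\Omega)}.
\]
In particular, there is a solution with $\norm u_\infty\le\norm u_{\Lambda^\eta}\le C_\Omega\norm f_{\Lambda^{(n-2)/2}}$.
\end{mainthm}

\begin{mainthm}\label{main2}
Let $n\ge3$ and $0<\gamma<\frac{n-2}2$. There is a bounded pseudoconvex domain $\Omega\subset\C^n$ of finite type, with smooth boundary defined by a polynomial, on which some $\db$-closed $(0,1)$-form in $\Lambda^\gamma(\Omega)$ has no bounded solution. Moreover, for each $s>\gamma$, some $\db$-closed $(0,1)$-form in $\Lambda^s(\Omega)$ has no solution in $\Lambda^{s-\gamma}(\Omega)$.
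\end{mainthm}

Thus all closed forms of class $\Lambda^s$ on all finite type domains in $\C^n$ have bounded solutions if and only if $s\ge(n-2)/2$. In $\C^3$, Main Theorem \ref{main1} gives the conclusion sought in \cite{GSS}, a H\"older continuous solution, for data of class $C^{1/2}$. Main Theorem \ref{main2} shows that $1/2$ cannot be lowered, and that for $n\ge5$ even data in $C^1(\overline\Omega)$ need not have bounded solutions. Its proof adapts Du's construction. No result of \cite{GSS} is used.

The paper is arranged as follows. Section \ref{s:ex} gives the examples that prove Main Theorem \ref{main2}. Section \ref{s:key} explains the method and collects the known results we need. In Section \ref{s:cap} we solve $\db$ in a norm defined by capacity. Section \ref{s:charts} constructs charts adapted to the Levi form, and Section \ref{s:weight} uses them to build a plurisubharmonic weight. In Section \ref{s:point} we obtain pointwise estimates. Main Theorem \ref{main1} is proved in Section \ref{s:proof}, and Section \ref{s:comments} has some closing comments.

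\section{Examples}\label{s:ex}

Following Sibony \cite{Si1} and Du \cite{Du}, we cut off a meromorphic function. As in \cite{Du}, a singular curve prevents any holomorphic correction, and as in \cite{Be,Du}, we sum over a sparse set of frequencies. To reach the exponent $(n-2)/2$ we use a curve cut out by $n-2$ equations of high degree.

\begin{proof}[Proof of Main Theorem \ref{main2}]
For integers $2\le d<m$, let
\[
\Omega=\Big\{(z_1,\dots,z_{n-2},\zeta,w):\ |w|^2+\sum_{j=1}^{n-2}|z_j^d-\zeta^d|^2+|\zeta|^{2m}<1\Big\}.
\]
The left side is a sum of nonnegative homogeneous plurisubharmonic polynomials. So $\Omega$ is star-shaped and pseudoconvex, with smooth boundary. It is bounded and real-analytic, hence of finite type \cite{DF,DA}. Put $a=(n-2)(d-1)$. Choose $d$ and then $m$ so large that $\frac{a-2}{2d}-\frac{a-1}{2m}>\gamma$. Given $s\ge\gamma$, choose $\nu$ with
\begin{equation}\label{eq:nu}
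\frac{a-1}{2m}+\gamma-s<\nu<\frac{a-2}{2d}-s.
\end{equation}

Let $\chi\in C^\infty(\C)$ vanish for $|\zeta|\le1/2$ and equal $1$ for $|\zeta|\ge1$. For $k=2,4,8,\dots$ put $t=k^{-1/(2d)}$ and
\[
V_k=w^k(z_1\cdots z_{n-2})^{d-1}\frac{\chi(\zeta/t)}{\zeta}.
\]
On the support of $\db V_k$ in $\Omega$ we have $t/2\le|\zeta|\le t$, and therefore
\[
|z_j|^d\le t^d+(1-|w|^2)^{1/2}=t^d\big(1+(k(1-|w|^2))^{1/2}\big).
\]
Powers of $k(1-|w|^2)$ are absorbed by $|w|^{k/2}\le e^{-k(1-|w|^2)/4}$. A derivative in $w$ costs a factor $k$, and any other derivative costs $t^{-1}\le k$. Hence $\norm{\db V_k}_{C^p(\overline\Omega)}\le C_pk^pt^{a-2}$ for all integers $p\ge0$. By interpolation, $\norm{\db V_k}_{\Lambda^s}\le Ck^st^{a-2}$. By \eqref{eq:nu}, the closed form $f=\sum_k k^\nu\db V_k$ lies in $\Lambda^s(\Omega)$.

Suppose $\db u=f$, where $u\in\Lambda^{s-\gamma}(\Omega)$ if $s>\gamma$ and $u$ is bounded if $s=\gamma$. The series $\sum k^\nu V_k$ converges smoothly on compact subsets of $\Omega$ and differs from $u$ by a holomorphic function. So
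\[
u_k:=\frac1{2\pi}\int_0^{2\pi}u(z,\zeta,e^{i\theta}w)e^{-ik\theta}\,d\theta=k^\nu V_k+H_k
\]
with $H_k$ holomorphic. The regularity of $u$ along circles gives $|u_k|\le Ck^{\gamma-s}$.

Put $w_k=(1-1/k)^{1/2}$ and $R=\frac12k^{-1/(2m)}$. If $\omega=(\omega_1,\dots,\omega_{n-2})$ is a tuple of $d$-th roots of unity, the disc $\{(\zeta\omega,\zeta,w_k):|\zeta|\le R\}$ lies in $\Omega$. Define
\[
I(g)=d^{2-n}\sum_\omega\frac{\omega_1\cdots\omega_{n-2}}{2\pi}\int_0^{2\pi}g(Re^{i\theta}\omega,Re^{i\theta},w_k)e^{-i(a-1)\theta}\,d\theta .
\]
A monomial $z^\alpha\zeta^\beta$ in the Taylor series of $H_k(\cdot,\cdot,w_k)$ contributes to $I(H_k)$ only if $|\alpha|+\beta=a-1$ and every $\alpha_j\equiv d-1\pmod d$. The second condition forces $|\alpha|\ge a$, so $I(H_k)=0$. For large $k$ we have $R>t$, so $I(V_k)=w_k^kR^{a-1}$. Thus $k^{\nu-(a-1)/(2m)}\le Ck^{\gamma-s}$ for all large $k$. This contradicts \eqref{eq:nu}.
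\end{proof}

\section{Key Ingredients}\label{s:key}

As in \cite{Ca2,Ra,GSS}, we solve $\db$ with weights on a slightly larger domain and then average over polydiscs. The difficulty is that a weight suited to one point gives a solution that is good only at that point. Our remedy is to control the $L^2$ norm of a single solution on every set in terms of the capacity of that set.

Here is the rough count behind the exponent. Within distance $\delta$ of the boundary, volume is at most about $\delta^2$ times capacity. The smallest polydiscs we must use have bounded capacity and volume $\delta^{n+1}$. This suggests a loss of $(n-1)/2$ derivatives. The weight of Section \ref{s:weight} recovers half a derivative, and finite type gives the further gain $\eta$.

From now on $\Omega$ is as in Main Theorem \ref{main1}. We write $H_\varphi(X)=\sum\varphi_{j\bar k}X_j\overline{X_k}$, abbreviate plurisubharmonic to psh, and let $B_t$ be the ball $\{|y|<t\}$ in $\C^n$. Defining functions are smooth on $\C^n$ and equal to a positive constant far away. By pseudoconvexity, any defining function $r$ satisfies
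\begin{equation}\label{eq:levi}
H_r(X)\ge-C|r||X|^2-C|X||\partial r(X)|
\end{equation}
on each bounded set. We put $D_t=\{r<t\}$ and $S_t=\{|r|<t\}$. For $p$ near $\partial\Omega$, let $\lambda_1(p)\le\dots\le\lambda_{n-1}(p)$ be the eigenvalues of $H_r$ on $\ker\partial r(p)$, and $\lambda_j^+=\max(\lambda_j,0)$. By \eqref{eq:levi}, $\lambda_1\ge-C|r|$.

\subsection{H\"ormander's theorem}

\begin{thm}[{\cite[Theorem 4.4.2]{Ho}}]\label{t:hor}
Let $O\subset\C^n$ be a bounded pseudoconvex open set, $\varphi$ psh on $O$, and $g$ a $\db$-closed $(0,q)$-form in $L^2(O,e^{-\varphi})$, $q\ge1$. Then $\db u=g$ has a solution with $\int_O|u|^2e^{-\varphi}\le C\int_O|g|^2e^{-\varphi}$, where $C$ depends only on $n$ and the diameter of $O$.
\end{thm}

\subsection{Capacity}

We use the following facts from Bedford--Taylor theory \cite{BT}, \cite[Chapters 3 and 4]{Kl}. For a Borel subset $E$ of a bounded domain $D$,
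\[
\Ca(E,D)=\sup\Big\{\int_E(dd^cv)^n:\ v\text{ psh on }D,\ -1\le v\le0\Big\}.
\]
It is monotone and subadditive in $E$, decreases as $D$ grows, is biholomorphically invariant, and is finite if $E\Subset D$. Let $D$ be strictly pseudoconvex and $E\Subset D$ open. The relative extremal function $\omega_E$ is psh on $D$, takes values in $[-1,0]$, equals $-1$ on $E$, tends to $0$ at $\partial D$, and satisfies $\int_D(dd^c\omega_E)^n=\Ca(E,D)$. If $-1\le v\le0$ is psh and $t>0$, then $\{\omega_E<-t\}\subset\{\omega_E<tv\}$. The comparison principle gives $\int_{\{\omega_E<tv\}}(dd^c(tv))^n\le\int_D(dd^c\omega_E)^n$. Hence
\begin{equation}\label{eq:sub}
\Ca(\{\omega_E<-t\},D)\le t^{-n}\Ca(E,D).
\end{equation}

\subsection{Catlin's functions}

Finite type is used only through the following theorem.

\begin{thm}[{\cite[Theorem 9.2]{Ca1}}]\label{t:cat}
Each point of $\partial\Omega$ has a neighborhood $U$ and constants $a,c>0$ such that, for all small $h$, there is a smooth psh function $\mu:U\cap\Omega\to[0,1]$ with $H_\mu(X)\ge ch^{-2a}|X|^2$ at the points of $U\cap\Omega$ within distance $h$ of $\partial\Omega$.
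\end{thm}

We need a global form of it. Part (ii) below is standard; compare \cite{Si2}.

\begin{lemma}\label{l:cat}
There are $\eta_0\in(0,1/2]$ and a defining function $r$ such that for all small $h>0$:
\begin{enumerate}
\item[(i)] there is a smooth $\mu_h:S_h\to[0,1]$ with $H_{\mu_h}(X)\ge h^{-2\eta_0}|X|^2$;
\item[(ii)] $D_h$ is strictly pseudoconvex.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any defining function $r_0$. Translate Catlin's functions for the scale $Ch$ outward by a suitable multiple of $h$. This gives functions $\mu^i$ on $U_i\cap\{|r_0|<h\}$, with Hessian at least $ch^{-2a}$, where finitely many fixed open sets $U_i$ cover $\partial\Omega$. Take $\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2=1$ near $\partial\Omega$. The terms $\chi_i^2e^{\mu^i}|\partial\mu^i(X)|^2$ absorb the cross terms in the Hessian of $\sum\chi_i^2e^{\mu^i-1}$, so this Hessian is at least $c'h^{-2a}-C$. This proves (i), for every defining function, with any small enough $\eta_0$.

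For a fixed small $h_0$ put $\varphi=\frac12e^{\mu_{h_0}-1}$, so that $H_\varphi(X)\ge2|\partial\varphi(X)|^2+\frac1{2e}h_0^{-2\eta_0}|X|^2$. Take $r=r_0e^\varphi$ near $\partial\Omega$. A complex tangent vector to $\{r=h\}$ satisfies $\partial r_0(X)=-r_0\partial\varphi(X)$. By \eqref{eq:levi} for $r_0$,
\[
H_{\log r}(X)\ge-C|X|^2-C|X||\partial\varphi(X)|-|\partial\varphi(X)|^2+H_\varphi(X),
\]
with $C$ independent of $h_0$. This is positive for $X\neq0$ if $h_0$ is small.
\end{proof}

Fix this $r$. Let $X^T$ be the projection of $X$ to $\ker\partial r$, and let $\mathcal L^+$ be the positive part of $H_r$ on that space. On $S_h$ we have
\[
H_{e^{r/h}}(X)\ge c\big(h^{-1}\mathcal L^+(X^T)+h^{-2}|\partial r(X)|^2\big)-C|X|^2 .
\]
This has two consequences. First, for a fixed large $C_0$,
\begin{equation}\label{eq:phi}
\varphi_h=e^{r/h}-1+C_0h^{2\eta_0}\mu_h\quad\text{is psh on }S_h.
\end{equation}
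Second, $\max(\mu_h+10e^{r/h},5)$ extends by the constant $5$ to a psh function on $D_h$ with values in $[5,30]$. On $S_{h/2}$ it equals $\mu_h+10e^{r/h}$. Since there are at least two complex tangential directions, its Hessian there has determinant at least $ch^{-2-2\eta_0}(1+\lambda_2^+/h)$. Therefore, for any domain $D\subset D_h$,
\begin{equation}\label{eq:vol}
\int_E(1+\lambda_2^+/h)\,dV\le Ch^{2+2\eta_0}\Ca(E,D),\qquad E\subset D\cap S_{h/2}.
\end{equation}

\section{$L^2$ Estimates in Terms of Capacity}\label{s:cap}

Let $D$ be a bounded strictly pseudoconvex domain, $O\Subset D$ open, $\Theta$ a bounded psh function on $D$, and $K\ge2$. For a form $g$ on $O$, define
\begin{equation}\label{eq:norm}
\ca(E)=\min\{1+\Ca(E,D),K\},\qquad
\norm g^2=\sup_{E\subset O\text{ open}}\frac1{\ca(E)}\int_E|g|^2e^{-\Theta}\,dV .
\end{equation}
Conditions of this kind go back to Maz'ya \cite{Ma}. Estimating capacities of sublevel sets is the method of Ko{\l}odziej \cite{Ko}, and a minimax passage from weighted $L^2$ bounds to uniform ones appears in work on the corona problem \cite{Am}. We have not seen the following combination before.

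\begin{thm}\label{t:cap}
If $O$ is pseudoconvex and $g$ is a $\db$-closed $(0,q)$-form on $O$ with $q\ge1$ and $\norm g<\infty$, then $\db u=g$ has a solution with
\[
\norm u\le C(\log K)^{(n+1)/2}\norm g .
\]
The constant $C$ depends only on $n$ and the diameter of $O$.
\end{thm}

\begin{proof}
Assume $\norm g=1$. Put $d\nu=|g|^2e^{-\Theta}dV$ on $O$, and $L=\lceil\log_2K\rceil$.

\emph{Step 1: one weight.} Let $E_1,\dots,E_m\subset O$ be open, let $t_i\ge0$ have sum $1$, and put $w=\sum t_i1_{E_i}/\ca(E_i)$. We construct a bounded psh function $\psi$ with
\begin{equation}\label{eq:maj}
w\le3\cdot2^{-\psi},\qquad\int_O2^{-\psi}\,d\nu\le CL^{n+1}.
\end{equation}
Write $w=w_0+w_1$, where $w_0$ consists of the terms with $\ca(E_i)=K$. Then $w_0\le2^{1-L}$ and $w_1\le1$. Also $\int w_1(dd^cv)^n\le1$ for every psh $v$ on $D$ with $-1\le v\le0$. So the open sets $G_l=\{w_1>2^{-l}\}$ satisfy $\Ca(G_l,D)\le2^l$. Define
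\[
\psi=L+\sum_{l=1}^L\omega_{G_l},\qquad 0\le\psi\le L .
\]
The sets $G_l$ increase and $G_0=\emptyset$. On $G_l\setminus G_{l-1}$ we have $\psi\le l-1$ and $w_1\le2^{1-l}$. Outside $G_L$ we have $w_1\le2^{-L}$. Thus $w_1\le2^{-\psi}$, and the first inequality in \eqref{eq:maj} follows.

For $l\le L$ we have $\psi\ge l+\sum_{k\le l}\omega_{G_k}$. So wherever $\psi<l-1$, some $k\le l$ has $\omega_{G_k}<-1/L$. By \eqref{eq:sub}, the open set $\{\psi<l-1\}$ has capacity at most $2^{l+1}L^n$. Since $\nu(E)\le\ca(E)$ for open $E\subset O$,
\[
\int_O2^{-\psi}d\nu\le\sum_{l=2}^L2^{2-l}(1+2^{l+1}L^n)+2^{1-L}K\le CL^{n+1}.
\]
This proves \eqref{eq:maj}. Theorem \ref{t:hor}, with weight $\Theta+\psi\log2$, now gives a solution $u\in L^2(O)$ with
\begin{equation}\label{eq:one}
\int_O|u|^2we^{-\Theta}\,dV<M:=C'L^{n+1}.
\end{equation}

\emph{Step 2: all sets at once.} Keep $E_1,\dots,E_m$ fixed. Let $\mathcal C$ be the set of $x\in\mathbb R^m$ for which some solution $u\in L^2(O)$ satisfies $\int_{E_i}|u|^2e^{-\Theta}\le x_i\ca(E_i)$ for all $i$. This set is convex. If it missed $(-\infty,M)^m$, a separating functional would give $t_i\ge0$ with sum $1$ and $\sum t_ix_i\ge M$ on $\mathcal C$. That contradicts \eqref{eq:one}.

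So the sets $\{u\in L^2(O):\db u=g,\ \int_E|u|^2e^{-\Theta}\le M\ca(E)\}$, indexed by open $E\subset O$, have the finite intersection property. They are weakly closed, and the one for $E=O$ is weakly compact. Hence they have a common point.
\end{proof}

\section{Setting up the Charts}\label{s:charts}

Fix $0<\e<1/10$ and an integer $N\ge1/\e$. From now on, constants may depend on $\Omega$ and $\e$, but not on the small parameters $h$ and $\delta$ or on the point considered. We write $y'=(y_2,\dots,y_{n-1})$ and $y''=(y_1,y')$.

A polynomial in $y_1,\overline{y_1}$ is \emph{mixed} if it contains only monomials $y_1^a\overline{y_1}^b$ with $a,b\ge1$. Let $|Q|_1$ be the sum of the moduli of its coefficients. Let $\mathcal Q$ be the compact set of real, subharmonic, mixed polynomials of degree at most $N$ with $|Q|_1=1$. For $Q\in\mathcal Q$ put
\[
\rho_Q(y)=\Re y_n+Q(y_1)+|y'|^2.
\]
A \emph{frame} at $p\in S_h$ is an orthonormal basis $e=(e_1,\dots,e_{n-1})$ of $\ker\partial r(p)$ consisting of eigenvectors for $\lambda_1,\dots,\lambda_{n-1}$, in this order. The frames at $p$ form a product of unitary groups, hence a connected set. If $p_k\to p$, any sequence of frames at the $p_k$ has a subsequence converging to a frame at $p$.

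The next lemma says that at each point either a large polydisc fits along the level set of $r$, or the level set is close to a model of Levi corank at most one. Its first step is a rescaling in the manner of Fefferman and Phong \cite{FP}. The second is the normal form of Catlin \cite{Ca2} and Cho \cite{Ch}.

\begin{lemma}\label{l:chart}
For small $h$, one can assign to each $p\in S_h$ and each frame $e$ at $p$ a number $\tau=\tau(p,e)\in(0,h^\e]$, continuous in $(p,e)$, and an automorphism $\Phi=\Phi_{p,e}$ of $\C^n$ with constant Jacobian and $\Phi(0)=p$, so that the following hold for $\rho_{p,e}=(r\circ\Phi-r(p))/h$.
\begin{enumerate}
\item[(i)] $|\Phi'|+|\nabla\rho_{p,e}|\le C$ on $B_2$, and $|\det\Phi'|^2\ge ch^n\tau^2$.
\item[(ii)] $\tau^{-2}\le C(h^{-2\e}+\lambda_2^+(p)/h)$.
\item[(iii)] As $h\to0$, the distance in $C^2(\overline{B_1})$ from $\rho_{p,e}$ to $\{\rho_Q:Q\in\mathcal Q\}$ tends to $0$, uniformly over the pairs with $\tau(p,e)\le h^{2\e}$.
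\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: rescaling by the eigenvalues.} Complete $e$ by the complex normal vector $e_n$ with $2\partial r(p)e_n=1$, and use the corresponding coordinates centered at $p$. Subtract from $z_n$ a quadratic and then a cubic holomorphic polynomial in $z''$, to remove the pure terms of those degrees. In the new coordinates, $r-r(p)$ becomes
\[
R(z)=\Re z_n+\sum_{j<n}\lambda_j|z_j|^2+\Re\sum_{i,j,k<n}c_{ijk}z_iz_j\overline{z_k}+O(|z''|^4+|z_n||z|),
\]
with $c_{ijk}=c_{jik}$. The coordinate change has bounded coefficients, continuous in $(p,e)$, and constant Jacobian of modulus comparable to $1$. Put
\[
\sigma=\max(\lambda_2,h^{1/2})^{1/2},\qquad\sigma_j=\max(\lambda_j,\sigma^2)^{1/2}\quad(j<n).
\]
Then $\sigma_1=\sigma_2=\sigma$, $\sigma_j\le C$, $h\le\sigma^4$, and $|\lambda_j|\le C\sigma_j^2$. We claim that
\begin{equation}\label{eq:cubic}
|c_{ijk}|\le Ct,\qquad t=\max(\sigma_j,\sigma_k).
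\end{equation}
Let $X$ be a unit vector in the span of the $j$-th and $k$-th coordinate directions. At points with $z_n=0$ and $|z''|\le t$, the quantities $h$, $R$ and $\partial R(X)$ are all $O(t^2)$. So \eqref{eq:levi} gives $H_R(X)\ge-Ct^2$ there. On the other hand,
\[
H_R(X)=2\Re\sum_{i,a,b}c_{iab}z_iX_a\overline{X_b}+O(t^2).
\]
The sum is linear in $z''$, so $\sum_{a,b}c_{iab}X_a\overline{X_b}=O(t)$ for each $i$. Polarization gives \eqref{eq:cubic}.

Put $\varrho_j=\sigma^2/\sigma_j\le\sigma$ for $j<n$, $\varrho_n=\sigma^4$, and
\[
R_1(x)=\sigma^{-4}R(\varrho_1x_1,\dots,\varrho_nx_n).
\]
Each derivative of $R_1$ is uniformly bounded on bounded sets. This is clear for derivatives that involve $x_n$ or have order at least $4$. The remaining ones are bounded at $0$, because $|\lambda_j|\varrho_j^2\le C\sigma^4$ and, by \eqref{eq:cubic}, $|c_{ijk}|\varrho_i\varrho_j\varrho_k\le C\sigma^4$. Also
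\begin{equation}\label{eq:jac}
\prod_{j=1}^n\varrho_j^2=\sigma^{4n}\prod_{3\le j<n}\sigma_j^{-2}\ge c\sigma^{4n}.
\end{equation}
Put $\kappa=h/\sigma^4$, so that $ch\le\kappa\le1$.

If $\lambda_2\le h^{1/2}$, then $\kappa=1$. In this case take $\tau=h^\e$ and define $\Phi$ by $x=(\tau y_1,y',y_n)$. Then (i) and (ii) hold, and (iii) does not apply. So assume $\lambda_2>h^{1/2}$. Then $\sigma^2=\lambda_2$ and
\[
R_1=\Re x_n+(\lambda_1/\sigma^2)|x_1|^2+|x'|^2+O(|x''|^3+|x_n||x|).
\]

\emph{Step 2: normal form.} Sums over $j$ now run over $2\le j<n$. For $m=3,\dots,N$ in turn, consider the terms
\[
\Re\Big(\alpha x_1^m+\sum\beta_jx_1^{m-1}x_j+2\sum\gamma_jx_1^{m-1}\overline{x_j}\Big)
\]
of the current Taylor series. Replace $x_j$ by $x_j-\gamma_jx_1^{m-1}$ and $x_n$ by $x_n-\alpha x_1^m-\sum\beta_jx_1^{m-1}x_j$. This removes those terms, and on $\{x_n=0\}$ it changes nothing else in degrees up to $m$. The substitutions have Jacobian $1$ and bounded coefficients, continuous in $(p,e)$. We end with a function $R_2$ whose Taylor polynomial of degree $N$ is
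\[
\Re x_n+Q_0(x_1)+|x'|^2+\Re\sum x_jA_j(x_1)+E(x).
\]
Here $Q_0$ and the $A_j$ are mixed. Each monomial of $E$ either contains $x_n$ or $\overline{x_n}$ and a further factor, or contains two factors from $x',\overline{x'}$ and a further factor.

\emph{Step 3: rescaling to level $h$.} Put
\[
P(t)=\kappa^{-1}|Q_0(t\,\cdot)|_1+\kappa^{-1/2}\sum|A_j(t\,\cdot)|_1,
\]
and let $\tau$ be the largest $t\le h^\e$ with $P(t)\le1$. The coefficients of the polynomial $P$ are nonnegative and continuous in $(p,e)$, so $\tau$ is continuous. Since $P(t)\le Ct^2/\kappa$ for $t\le1$,
\begin{equation}\label{eq:tau}
\tau\ge\min(h^\e,c\kappa^{1/2}).
\end{equation}
As $\kappa^{-1}=\lambda_2^2/h\le C\lambda_2/h$, this gives (ii). It also shows that $\tau=h^\e$ when $\lambda_2\le2h^{1/2}$, so the two cases fit together continuously.

Define $\Phi$ by the preceding substitutions and $x=(\tau y_1,\kappa^{1/2}y',\kappa y_n)$. By \eqref{eq:jac}, $|\det\Phi'|^2\ge c\sigma^{4n}\tau^2\kappa^n=ch^n\tau^2$. Let $\xi=\max(\tau,\kappa^{1/2})\le1$. On each fixed ball, $|\Phi'|\le C\xi$ and
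\begin{equation}\label{eq:model}
\rho_{p,e}=\Re y_n+Q(y_1)+|y'|^2+\Re\sum y_j\widetilde A_j(y_1)+O(\xi)\quad\text{in }C^2,
\end{equation}
where $Q$ and the $\widetilde A_j$ are mixed and $|Q|_1+\sum|\widetilde A_j|_1=P(\tau)\le1$. Indeed, $E$ contributes $O(\xi)$. The Taylor remainder contributes $O(\xi^{N+1}/\kappa)$, which is $O(\xi)$ because $\tau^N\le h\le C\kappa$ and $\kappa^{N/2}\le\kappa$. This proves (i).

For (iii), take any sequence of pairs with $h\to0$ and $\tau\le h^{2\e}$. Then $P(\tau)=1$, and $\xi\to0$ by \eqref{eq:tau}. Along a subsequence the polynomials in \eqref{eq:model} converge. By \eqref{eq:levi}, on each fixed ball
\[
H_{\rho_{p,e}}(Y)\ge-C\xi^2|Y|^2-C\xi|Y||\partial\rho_{p,e}(Y)|,
\]
so the limit is psh on all of $\C^n$. In the limit, therefore, $\Delta Q+\Re\sum y_j\Delta\widetilde A_j\ge0$ for every $y'$. This forces $\Delta\widetilde A_j=0$. A harmonic mixed polynomial vanishes, so $\widetilde A_j=0$ and $Q\in\mathcal Q$.
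\end{proof}

Call $(p,e)$ \emph{short} if $\tau(p,e)\le h^{2\e}$. Short pairs have local barriers.

\begin{lemma}\label{l:barrier}
There are $N_0\ge1$ and a finite family of smooth functions $b$, with $\big|b(y)-|y|^2\big|\le\e$ on $B_1$, such that for small $h$ and every short pair, $N_0e^{\rho_{p,e}}-b$ is psh on $B_1$ for some $b=b_{p,e}$ in the family.
\end{lemma}

\begin{proof}
Fix $Q\in\mathcal Q$. Since $\Delta Q\not\equiv0$, the compact set $Z=\{|y_1|\le1:\Delta Q(y_1)=0\}$ has area zero. The function $e^{\rho_Q}$ is psh. If $Y\ne0$ is a null vector of its Hessian at $y\in\overline{B_1}$, then $y_1\in Z$, $Y'=0$ and $\partial\rho_Q(Y)=0$. Hence $|Y|^2\le C_1|Y_1|^2$.

There is a smooth $\beta(y_1)$ with $|\beta|\le\e$ on the unit disc and $\beta_{1\bar1}>C_1$ on $Z$: take a multiple of the logarithmic potential of a cutoff function that equals $1$ on $Z$ and has support of small area. For $b=|y|^2-\beta(y_1)$, the Hessian of $-b$ is positive on all the null vectors above. By compactness, $N_0e^{\rho_Q}-b$ is strictly psh on $\overline{B_1}$ for large $N_0$.

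The same $N_0$ and $b$ work for all nearby elements of $\mathcal Q$, and $N_0$ may be increased. Since $\mathcal Q$ is compact, one $N_0$ and finitely many $b$ give a uniform positive lower bound for these Hessians. Now apply Lemma \ref{l:chart}(iii).
\end{proof}

\section{Building a Plurisubharmonic Weight}\label{s:weight}

For small $\delta>0$ put $\ell=\log(1/\delta)$ and $h=\delta^{1-2\e}$. We write $X\lessapprox Y$ if $X\le C\delta^{-a\e}Y$ with $a$ depending \emph{only on $n$}. We want $e^{-\Theta}$ large enough to make up for small charts, but small enough for \eqref{eq:vol} to apply.

\begin{prop}\label{p:weight}
For small $\delta$ there is a continuous psh function $\Theta_\delta$ on $D_{2\delta}$ such that:
\begin{enumerate}
\item[(a)] $-2\ell\le\Theta_\delta\le6\e\ell$;
\item[(b)] $e^{-\Theta_\delta}\lessapprox1+\lambda_2^+/h$ wherever $r>-\delta^{1-\e}$;
\item[(c)] for each $z\in S_{2\delta}$ there is an injective holomorphic map $\Psi:B_1\to\C^n$ with constant Jacobian and
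\[
\Psi(0)=z,\quad|\Psi'|\le C,\quad|\nabla(r\circ\Psi)|\le Ch,\quad\delta^ne^{\Theta_\delta(z)}\lessapprox|\det\Psi'|^2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We take the supremum of a family of local functions on $S_h$, which we call pieces. Each short pair gives the piece
\[
\theta_{p,e}(\Phi_{p,e}(y))=2\log\tau(p,e)-2\ell\,b_{p,e}(y)+3\e\ell,\qquad|y|<1.
\]
It satisfies
\begin{equation}\label{eq:piece}
\e\ell\le\theta_{p,e}(\Phi_{p,e}(y))-2\log\tau(p,e)+2\ell|y|^2\le5\e\ell .
\end{equation}
Let $\mathcal A$ be the set of points of $S_h$ at which no frame gives a short pair. It is open, by continuity of $\tau$ and compactness of frames. The last piece is the constant $2\log h^{2\e}$ on $\mathcal A$.

For $z\in S_h$, let $\theta(z)$ be the supremum of the pieces defined at $z$. Then $\theta\le5\e\ell$. Using a piece centered at $z$, or the constant piece, we get from Lemma \ref{l:chart}(ii) that
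\begin{equation}\label{eq:low}
e^{-\theta(z)}\le C\big(h^{-4\e}+\lambda_2^+(z)/h\big).
\end{equation}
In particular $\theta\ge-\ell$ for small $\delta$.

We claim that near each $z\in S_h$, $\theta$ is the supremum of a uniformly Lipschitz family of pieces, all defined on one neighborhood of $z$. By \eqref{eq:piece}, $\theta_{p,e}\le-1.1\,\ell$ where $|y|\ge0.9$, so these values do not affect the supremum. For fixed $h$, Lemma \ref{l:chart}(i) and (ii) bound the inverse of $\Phi_{p,e}'$ on $B_2$ uniformly in $(p,e)$. So for a small ball $W$ about $z$, every piece for which $\Phi_{p,e}(B_{0.9})$ meets $W$ is defined on all of $W$, with a uniform Lipschitz constant.

The constant piece needs attention only if $z\in\partial\mathcal A$. In that case some frame at $z$ has $\tau\le h^{2\e}$, since $z\notin\mathcal A$. Some frame at $z$ has $\tau\ge h^{2\e}$, by taking a limit from $\mathcal A$. The frames at $z$ form a connected set, so one of them has $\tau=h^{2\e}$. By \eqref{eq:piece}, its piece exceeds the constant piece near $z$, and the constant piece can be dropped there. This proves the claim.

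Put $N_1=6N_0$, and recall $\varphi_h$ from \eqref{eq:phi}. We have $e^{\rho_{p,e}}=e^{-r(p)/h}e^{r/h}\circ\Phi_{p,e}$ with $e^{-r(p)/h}\le3$. Both $\varphi_h$ and $\varphi_h-e^{r/h}$ are psh. So by Lemma \ref{l:barrier}, the sum of $N_1\ell\varphi_h$ and any piece is psh. By the claim, $N_1\ell\varphi_h+\theta$ is continuous and psh on $S_h$. Near $\{r=-h\}$ we have $\varphi_h\le-1/2$, so this function is less than $-2\ell$ there. Hence
\[
\Theta_\delta=\max(N_1\ell\varphi_h+\theta,-2\ell)\ \text{ on }S_h,\qquad\Theta_\delta=-2\ell\ \text{ on }\{r\le-h\}
\]
is continuous and psh on $D_h\supset D_{2\delta}$.

For small $\delta$ we have $N_1\ell\varphi_h\le1$ where $r<2\delta$, and $|N_1\ell\varphi_h|\le1$ where $|r|<\delta^{1-\e}$. This gives (a), and with \eqref{eq:low} it gives (b).

For (c), note that $\Theta_\delta(z)\le\theta(z)+1$, and choose a piece whose value at $z$ is at least $\theta(z)-1$. If it is the constant piece, take $\Psi=\Phi_{z,e}$ for any frame $e$; then $\tau>h^{2\e}$. Otherwise $z=\Phi_{p,e}(y_0)$ with $|y_0|<1$, and we take $\Psi(y)=\Phi_{p,e}(y_0+y)$. In both cases $e^{\Theta_\delta(z)}\lessapprox\tau^2$, and Lemma \ref{l:chart}(i) gives (c).
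\end{proof}

For a form on an open set $O\subset D_\delta$, let $\norm\cdot_\delta$ be the norm \eqref{eq:norm} with $D=D_{2\delta}$, $K=\delta^{-n}$ and $\Theta=\Theta_\delta$. To compare consecutive scales, let $\norm\cdot_\delta'$ be the same norm with $\Theta=\max(\Theta_\delta,\Theta_{2\delta})$. This weight is psh on $D_{2\delta}$ and also satisfies (a) and (c). Capacity decreases as the domain grows, so
\begin{equation}\label{eq:two}
\norm g_\delta'\le\min(\norm g_\delta,\norm g_{2\delta}),\qquad\norm g_{L^2(O)}\lessapprox\delta^{-n/2}\norm g_\delta' .
\end{equation}
The second inequality follows from (a) by taking $E=O$. For either norm, Theorem \ref{t:cap} solves $\db u=g$ on pseudoconvex $O$ with $\norm u\lessapprox\norm g$.

\section{From $L^2$ Estimates to Pointwise Estimates}\label{s:point}

The first lemma bounds the norm of the data. The second recovers the sup-norm of a solution.

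\begin{lemma}\label{l:data}
If $|g|\le\big(\delta/(\delta+|r|)\big)^{3/\e}$ on an open set $O\subset D_\delta$, then $\norm g_\delta\lessapprox\delta^{1+\eta_0}$.
\end{lemma}

\begin{proof}
Let $E\subset O$ be open. Where $r\le-\delta^{1-\e}$, property (a) gives $|g|^2e^{-\Theta_\delta}\le\delta^4$. On $E'=E\cap\{r>-\delta^{1-\e}\}$, property (b) gives
\[
\int_{E'}|g|^2e^{-\Theta_\delta}\lessapprox\int_{E'}(1+\lambda_2^+/h).
\]
By \eqref{eq:vol}, the right side is $\lessapprox\delta^{2+2\eta_0}\Ca(E,D_{2\delta})$. It is also at most $Ch^{-1}\delta^{1-\e}\le C\delta^{2+2\eta_0}\delta^{-n}$, because $2+2\eta_0\le3\le n$. So $\int_E|g|^2e^{-\Theta_\delta}\lessapprox\delta^{2+2\eta_0}\ca(E)$.
\end{proof}

\begin{lemma}\label{l:point}
Let $U'\Subset U$ be fixed balls, and let $w$ be harmonic on $O=U\cap D_\delta$. Then
\[
\sup_{U'\cap D_{\delta/2}}|w|\lessapprox\sup_O|\db w|+\delta^{-n/2}\norm w_\delta'.
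\]
\end{lemma}

\begin{proof}
Let $\Theta=\max(\Theta_\delta,\Theta_{2\delta})$, and let $Y$ be the right side of the inequality. Choose balls $U'\Subset U_2\Subset U_1\Subset U$. On $G=U_1\cap S_{3\delta/4}$ put
\[
d(z)=\min\{3/4-|r(z)|/\delta,\ \operatorname{dist}(z,\partial U_1)\},\qquad m=d^ne^{\e\Theta}|w|.
\]
The function $m$ is continuous on $\overline G$ and vanishes on $\partial G$. Let $z_*\in G$ be a point where it is largest, and $d_*=d(z_*)$. We show that $m(z_*)\lessapprox Y$. This is clear if $|w(z_*)|\le\sup|\db w|$, so assume the opposite.

Take $\Psi$ from (c) at $z_*$, and put $\varrho=cd_*\delta^{2\e}$ with $c$ small. Since $h\varrho=cd_*\delta$, the set $\Psi(B_\varrho)$ lies in $G$, and $d\ge d_*/2$ on it. By (a), $\Theta$ varies by at most $3\ell$. So the maximality of $m(z_*)$ gives $|w\circ\Psi|\le2^n\delta^{-3\e}|w(z_*)|$ on $B_\varrho$. Also $|\db(w\circ\Psi)|\le C|w(z_*)|$ there. The interior H\"older estimate for $\db$, which follows from the Bochner--Martinelli formula, gives
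\[
|w(\Psi(y))-w(z_*)|\le C(|y|/\varrho)^{1/2}\delta^{-3\e}|w(z_*)|,\qquad|y|\le\varrho/2.
\]
Thus $|w|\ge|w(z_*)|/2$ on $E=\Psi(B_{\varrho'})$, where $\varrho'=c'\delta^{6\e}\varrho$ with $c'$ small. Using maximality again, $e^{\e\Theta}\le2^{n+1}e^{\e\Theta(z_*)}$ on $E$. Hence $\Theta\le\Theta(z_*)+C$ on $E$. By (c),
\[
\delta^nd_*^{2n}|w(z_*)|^2\lessapprox|w(z_*)|^2e^{-\Theta(z_*)}|\det\Psi'|^2\varrho'^{\,2n}\le C\int_E|w|^2e^{-\Theta}.
\]
Finally, $\Ca(E,D_{2\delta})\le\Ca(B_{\varrho'},B_\varrho)\le\Ca(B_{1/2},B_1)$. So the last integral is at most $C(\norm w_\delta')^2$, and $m(z_*)\lessapprox Y$.

By (a), it follows that $|w|\le Y_1$ on $U_2\cap\{|r|\le\delta/2\}$, with $Y_1\lessapprox Y$. The function $\max(|w|-Y_1,0)$ on $U_2\cap\Omega$, extended by zero, is then subharmonic on $U_2$. By the sub-mean value inequality it is at most $C\norm w_{L^2(O)}$ on $U'$. Now use \eqref{eq:two}.
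\end{proof}

\section{Proof of Main Theorem \ref{main1}}\label{s:proof}

We approximate $f$ by closed forms on a shrinking sequence of neighborhoods of $\overline\Omega$, as in Dufresnoy \cite{Df}. All corrections are estimated in the capacity norms, so that Lemma \ref{l:point} is applied only once.

Put $\eta=\eta_0/2$ and $\alpha=s-\frac{n-2}2+\eta$. Then $0<\alpha<s$. Constants may now depend on $s$, and we assume $\norm f_{\Lambda^s}\le1$. We use the classical Hardy--Littlewood characterization \cite{Kr}: if $w$ is harmonic on $\Omega$, $\beta>0$, and $M>\beta$ is an integer, then
\begin{equation}\label{eq:HL}
\norm w_{\Lambda^\beta(\Omega)}\sim\sup_\Omega|w|+\sup_\Omega|r|^{M-\beta}|\nabla^Mw|.
\end{equation}
Fix an integer $M\ge s+3/\e$.

\subsection{Reduction to harmonic data}

Extend $f$ to a compactly supported form $\widetilde f\in\Lambda^s(\C^n)$. The operator $\db\,\db^*+\db^*\db$ is a multiple of the Laplacian; let $\Gamma$ be its fundamental solution. Then $v=\db^*(\Gamma*\widetilde f)$ has bounded norm in $\Lambda^{s+1}(\Omega)$, and $\widetilde f-\db v=\db^*(\Gamma*\db\widetilde f)$. Replacing $f$ by $f-\db v$, we may assume that $\db f=0$ and $\db^*f=0$ on $\Omega$. Then $f$ has harmonic coefficients, and $|\nabla^Mf|\le C|r|^{s-M}$ by \eqref{eq:HL}.

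\subsection{Local approximations}

Choose finitely many balls $U_i''\Subset U_i'\Subset U_i$, $i\ge1$, such that the $U_i''$ cover $\partial\Omega$, and real vectors $\nu_i$ with $\partial_{\nu_i}r\ge2$ near $\overline{U_i}$. Let $\delta_j=2^{-j}\delta_0$, with $\delta_0$ small. On $U_i\cap D_{\delta_j}$ define
\[
f_{i,j}(z)=\sum_{m<M}\frac{\delta_j^m}{m!}(\partial_{\nu_i}^mf)(z-\delta_j\nu_i).
\]
These forms are annihilated by $\db$ and $\db^*$, and they converge to $f$ locally uniformly in $U_i\cap\Omega$ as $j\to\infty$. Add an open set $U_0\Subset\Omega$ so that the $U_i$ cover $\overline\Omega$, and put $\nu_0=0$ and $f_{0,j}=f$.

The value $f_{i,j}(z)$ is the Taylor polynomial of $f$ of degree $M-1$, centered at $x=z-\delta_j\nu_i$ and evaluated at $z$. Its derivative with respect to the center $x$ is $O(|z-x|^{M-1}|\nabla^Mf(x)|)$. Let $z\in U_i\cap U_k\cap D_{\delta_j}$ and $j'\in\{j-1,j\}$, $j'\ge0$. Every point $x$ of the segment from $z-\delta_j\nu_i$ to $z-\delta_{j'}\nu_k$ satisfies $-r(x)\ge c(\delta_j+|r(z)|)$. Therefore
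\begin{equation}\label{eq:diff}
|f_{i,j}-f_{k,j'}|\le C\delta_j^s\Big(\frac{\delta_j}{\delta_j+|r|}\Big)^{M-s}\quad\text{on }U_i\cap U_k\cap D_{\delta_j}.
\end{equation}

Let $\chi_i$ be a partition of unity near $\overline\Omega$ subordinate to the $U_i$, and put $F_j=\sum_i\chi_if_{i,j}$ on $D_{\delta_j}$. On $U_k\cap D_{\delta_j}$,
\[
F_j-f_{k,j}=\sum_i\chi_i(f_{i,j}-f_{k,j}),\qquad\db F_j=\sum_i\db\chi_i\wedge(f_{i,j}-f_{k,j}).
\]
So $F_j-f_{k,j}$, $\db F_j$ and $F_j-F_{j-1}$ all obey the bound in \eqref{eq:diff}. From here on $\lessapprox$ refers to $\delta=\delta_j$. By Lemma \ref{l:data}, each of these three forms has $\norm\cdot_{\delta_j}\lessapprox\delta_j^{s+1+\eta_0}$.

\subsection{Solving at each scale}

The sets $D_{\delta_j}$ and $U_i\cap D_{\delta_j}$, $i\ge1$, are pseudoconvex. We apply Theorem \ref{t:cap} three times. First, with $q=2$, we find $c_j$ on $D_{\delta_j}$ with
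\[
\db c_j=\db F_j,\qquad\norm{c_j}_{\delta_j}\lessapprox\delta_j^{s+1+\eta_0}.
\]
Then $g_j=F_j-c_j$ is closed. Second, for $i\ge1$ we find $v_{i,j}$ on $U_i\cap D_{\delta_j}$ with
\[
\db v_{i,j}=g_j-f_{i,j},\qquad\norm{v_{i,j}}_{\delta_j}\lessapprox\delta_j^{s+1+\eta_0}.
\]
Third, for $j\ge1$, \eqref{eq:two} gives $\norm{g_j-g_{j-1}}'_{\delta_j}\lessapprox\delta_j^{s+1+\eta_0}$. So we find $u_j$ on $D_{\delta_j}$ with
\[
\db u_j=g_j-g_{j-1},\qquad\norm{u_j}_{\delta_j}'\lessapprox\delta_j^{s+1+\eta_0}.
\]
Also choose $u_0$ on $D_{\delta_0}$ with $\db u_0=g_0$ and $\norm{u_0}_{L^2}\le C$, by Theorem \ref{t:hor}.

On $U_i\cap D_{\delta_j}$ put $w_{i,0}=u_0-v_{i,0}$ and, for $j\ge1$, $w_{i,j}=u_j-v_{i,j}+v_{i,j-1}$. Then
\[
\db w_{i,0}=f_{i,0},\qquad\db w_{i,j}=f_{i,j}-f_{i,j-1}.
\]
The right sides are annihilated by $\db^*$, so every $w_{i,j}$ is harmonic. For $j\ge1$, \eqref{eq:diff} gives $|\db w_{i,j}|\le C\delta_j^s$, and \eqref{eq:two} gives $\norm{w_{i,j}}'_{\delta_j}\lessapprox\delta_j^{s+1+\eta_0}$. Since $\eta_0\le\frac{n-2}2$, Lemma \ref{l:point} and \eqref{eq:two} yield
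\begin{equation}\label{eq:final}
\sup_{U_i'\cap D_{\delta_j/2}}|w_{i,j}|+\norm{u_j}_{L^2}+\norm{c_j}_{L^2}+\norm{v_{i,j}}_{L^2}\le C\delta_j^{\,s-\frac{n-2}2+\eta_0-a\e}.
\end{equation}
For $j=0$ this follows from the $L^2$ bounds and harmonicity. The number $a$ depends only on $n$. We now fix $\e$ so that $a\e\le\eta_0/2$. The right side of \eqref{eq:final} is then at most $C\delta_j^\alpha$.

\subsection{Summation}

By \eqref{eq:final}, $u=\sum_ju_j$ converges in $L^2(\Omega)$. Its partial sums solve $\db(u_0+\dots+u_J)=F_J-c_J$, and the right side tends to $f$ in $L^2_{\rm loc}(\Omega)$. So $\db u=f$, and $u$ is harmonic. Since $v_{i,J}\to0$ in $L^2$, we also have $u=\sum_jw_{i,j}$ on $U_i\cap\Omega$.

If $z\in U_i''\cap\Omega$, the ball about $z$ of radius $c(\delta_j+|r(z)|)$ lies in $U_i'\cap D_{\delta_j/2}$. The derivative estimates for harmonic functions and \eqref{eq:final} give
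\[
|u(z)|\le C\sum_j\delta_j^\alpha\le C,\qquad
|\nabla^Mu(z)|\le C\sum_j\frac{\delta_j^\alpha}{(\delta_j+|r(z)|)^M}\le C|r(z)|^{\alpha-M}.
\]
On the remaining compact part of $\Omega$, the same bounds follow from $\norm u_{L^2}\le C$. By \eqref{eq:HL}, $\norm u_{\Lambda^\alpha(\Omega)}\le C$. \qed

\section{Some Comments}\label{s:comments}

By taking $\e$ smaller, one can use any $\eta<\eta_0$ in Main Theorem \ref{main1}, where $\eta_0$ is the exponent in Lemma \ref{l:cat}. Main Theorem \ref{main2} shows that $\eta$ cannot be chosen independently of the domain.

The sharpness proved here concerns the class of all finite type domains. We do not determine the best exponent for an individual domain, nor which domains admit estimates with no loss. Our solution comes from a separation argument, so the proof gives neither a linear solution operator nor estimates for the canonical solution.

\end{document}
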